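# Global polynomial-time Bayesian data assimilation for the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider inference on the initial state of the two-dimensional Navier–Stokes equations from $N$ noisy velocity measurements taken at positive times. This non-linear inverse problem is only logarithmically stable, and the existing theory of polynomial-time inference does not apply to it. We prove that the posterior distribution arising from a fixed, sufficiently smooth Gaussian process prior can be sampled to any polynomial precision in polynomial time, without a warm start. After one pass through the data, the algorithm needs $O(\log^3N)$ PDE solves. The viscosity, the observation window and the size of the solution are arbitrary. We also prove a non-linear Bernstein–von Mises theorem: in total variation, the posterior is asymptotically the image of a Gaussian measure under an explicit map which moves $O(\log N)$ Fourier modes. The algorithm is initialised by a polynomial-time estimator which attains the minimax rate for the initial state. The proofs rest on a generalized stability estimate with exponential weights in time.

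## 1. Main ideas and overview

Data assimilation is the task of inferring the state of a dynamical system from noisy measurements of its trajectory. Its standard mathematical model, motivated by weather forecasting, is the incompressible Navier–Stokes system on the torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$,

$$u'+Au+B(u,u)=f,\qquad u(0)=\theta. \tag{1}$$

Here $A=-\nu\Delta$ with viscosity $\nu>0$, and $B(v,w)$ is the Leray projection of $(v\cdot\nabla)w$. All fields are divergence free with mean zero. The force $f$ is a known, time-independent trigonometric polynomial. We write $u_\theta$ for the solution. The data $Z^{(N)}=(Y_i,t_i,X_i)_{i=1}^N$ are

$$Y_i=u_{\theta_0}(t_i,X_i)+\varepsilon_i,\qquad t_i\sim\mathsf m,\quad X_i\sim\mathrm{Unif}(\mathbb T^2),\quad\varepsilon_i\sim N(0,I_2), \tag{2}$$

with all variables independent. The law $\mathsf m$ is uniform on a finite set or on an interval, with smallest point $T>0$ and largest point $T'$. A single snapshot is allowed.

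The Bayesian approach [10] assigns to $\theta$ the Gaussian prior $\Pi=N(0,A^{-\alpha})$ and bases all estimates and forecasts on the posterior

$$d\Pi(\theta\mid Z^{(N)})\propto e^{\ell_N(\theta)}\,d\Pi(\theta),\qquad \ell_N(\theta)=-\frac12\sum_{i=1}^N|Y_i-u_\theta(t_i,X_i)|^2. \tag{3}$$

Wang [23] asks when non-linear inverse problems admit methods with both statistical guarantees and polynomial cost. He constructs such methods for elliptic problems in which the unknown enters an equation on the region where the solution is observed. He singles out data assimilation as a class to which these ideas do not directly apply. We address the following question.

> *Computation problem for data assimilation.* Can the trajectory $u_{\theta_0}$ be estimated, and the posterior (3) be sampled, at a cost polynomial in $N$ and without an initial guess?

The obstacle is severe ill-posedness. A Fourier mode of frequency $n$ is damped by $e^{-cn^2}$ before the first observation, so no Hölder stability estimate holds [19]. Moreover, the non-linearity is not small compared with the linear term. For example, take $f=0$ and perturb the zero flow by two modes with wave vectors $(n,n)$ and $(n+1,n)$. The linear response at time $T$ is exponentially small in $n$. The second-order response contains the mode $(1,0)$ and is only polynomially small. One therefore expects the posterior to lie along a thin curved ridge. Exhaustive search over the roughly $\log N$ informed modes would cost $\exp(c\log^2N)$.

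### 1.1 A global polynomial-time theorem

By a *solve* we mean the solution of one initial value problem for (1), for its linearisation with a source term, or for the adjoint equation.

**Theorem 1.1.** *Let $\alpha>9$ and $R,b>0$. There is a randomised algorithm, with input $Z^{(N)}$ and output $\vartheta$, such that the following holds for all large $N$.*

*(i) Let $\|\theta_0\|_{H^{\alpha-3}}\le R$. With probability at least $1-N^{-b}$ under the law of the data, $\vartheta$ can be coupled with an exact draw $\vartheta'\sim\Pi(\cdot\mid Z^{(N)})$ so that*

$$\Pr\big(\|\vartheta-\vartheta'\|_{L^2}>N^{-b}\ \big|\ Z^{(N)}\big)\le N^{-b}.$$

*(ii) The algorithm reads the data once, using $O(N\log^6N)$ operations, and then performs $O(\log^3N)$ solves. When the solves are discretised, its total number of arithmetic operations is deterministically $O(N^\gamma)$ for some $\gamma<\infty$.*

The prior is neither truncated nor rescaled with $N$, and (3) involves the exact solution of (1). Draws from the prior lie in $H^{\alpha-3}$ almost surely. Two statistical results are obtained on the way: convergence rates for a polynomial-time point estimator (Theorem 2.4) and a description of the posterior in total variation (Theorem 2.5).

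### 1.2 Generalized stability with exponential weights

Following [23], we use stability estimates which remain valid for functions that do not solve the equation. Let $\mathcal L$ be the linearisation of (1) along a trajectory, let $\sigma$ be a noise level, and put $\omega(t)=\sigma^{-\frac23\min(t/T,1)}$. In suitable norms, we show that

$$\|\omega w\|\lesssim\|w(0)\|+\sigma^{-1}\|w\|_{\rm observed}+\|\omega^2\mathcal Lw\|,$$

uniformly in $\sigma$. We also show that the observed effect of the residual $\mathcal Lw$ can be cancelled, to accuracy $\sigma\|\omega^2\mathcal Lw\|$, by changing $O(\log(1/\sigma))$ modes of the initial state.

The weight on the residual is exactly the square of the weight on $w$. A quadratic non-linearity is therefore a small perturbation in these norms, however small $\sigma$ is. The classical logarithmic convexity argument [4] loses a factor $e^{CT}$ in the exponent of the weight, which would confine us to short windows or small solutions. We remove this loss by using analyticity in time (Lemma A.1).

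### 1.3 Straightening the posterior

A contraction argument in space and time now gives a change of variables $\theta=\Psi(\zeta)$ under which the forward map is linear, up to an error below the noise level. We prove that $\Psi$ nearly preserves volume and the prior density. The posterior is thus close to the image under $\Psi$ of the Gaussian posterior of the linearised model, and rejection sampling removes the remaining error. The same map turns Gauss–Newton steps into a convergent iteration, which supplies the point of linearisation.

### 1.4 Discussion and comparison with related literature

*Statistical guarantees.* Nickl and Titi [19] prove logarithmic stability and posterior consistency for rescaled Gaussian priors, and show that logarithmic rates for $\theta_0$ are unavoidable. Konen and Nickl [16] prove a Bernstein–von Mises theorem when the observation times reach down to zero, in which case the problem is only mildly ill-posed. Nudging algorithms [2] track the state as $t\to\infty$, but give neither the initial state nor the posterior.

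*Computational guarantees.* The polynomial-time sampling theory of [20, 7, 18, 23] needs the linearised forward map to have polynomially decaying singular values, and proceeds through local log-concavity. The first property fails here, and we do not use the second. The spectral gaps in [15] are independent of the discretisation but are not controlled polynomially in $N$. Cold-start Markov chains can be exponentially slow in non-linear regression [3]. To our knowledge, Theorem 1.1 is the first polynomial-time guarantee for an infinite-dimensional posterior in a severely ill-posed non-linear inverse problem.

*Origins of the techniques.* Dirichlet quotients and convexity arguments in complex time go back to [1, 4]. The cancellation used in Lemma 2.1 appears in [9]. Weights under which a non-linear term can be absorbed are familiar from control theory [13] and from Carleman contraction methods [6, 17]. The inverse of $\Psi$ is a variant of the randomize-then-optimize map [5], and is related in spirit to the normal form of Foias and Saut [11]. The view that ill-conditioned least squares problems become nearly linear in suitable coordinates is advocated in [21]. Our contribution is to prove such properties uniformly in the noise level.

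### Some notation

Let $H$ be the space of divergence-free, mean-zero fields in $L^2(\mathbb T^2)^2$, with norm $\|\cdot\|$. Its real Fourier basis $(e_j)$ satisfies $Ae_j=\lambda_je_j$ with $\lambda_j\asymp j$. The norm of $H^s$ is $\|h\|_s=\|A^{s/2}h\|$. For $s\ge2$ and $l\ge1$ we also use

$$|h|_{s,l}^2=\sum_j\lambda_j^2\min(\lambda_j,l)^{s-2}\langle h,e_j\rangle^2\le\|h\|_s^2.$$

The observation space is $\mathcal H=L^2(\mathsf m;H)$, and $\|v\|_N^2=N^{-1}\sum_i|v(t_i,X_i)|^2$. Orthogonal projections in $H$ or $\mathcal H$ are written $P_E$, $P_{\mathcal V}$. We set

$$u_0=u_{\theta_0},\qquad T_1=2T',\qquad L=\log N,\qquad\delta_N=L^{3/2}N^{-1/2}.$$

Constants $c,C$ may depend on $\nu,f,\mathsf m$ and on fixed radii and exponents. They do not depend on $N$ or on a noise level.

## 2. Main results for the Navier–Stokes model

### 2.1 Stability estimates

Fix $R_2\ge1$ and a base point $\theta_*$ with $\|\theta_*\|_2\le R_2$. Write $u_*=u_{\theta_*}$ and, on $[0,T_1]$,

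$$\mathcal Lw=w'+Aw+B(u_*,w)+B(w,u_*).$$

We denote the solution of $\mathcal Lw=F$, $w(0)=\xi$ by $w=U\xi+\mathcal K_0F$.

Our first estimate is logarithmic. Its constant depends only on the base point, and not on the size of the perturbation. This is what allows us to treat a fixed Gaussian prior.

**Lemma 2.1.** *Let $s\ge2$ and $h\in H^2$, and let $w$ be either $u_{\theta_*+h}-u_*$ or $Uh$. If $l\ge1$ and $\|w\|_{\mathcal H}\le e^{-l/4}$, then*

$$\|h\|\le Cl^{-s/2}|h|_{s,l}+e^{-l/8}.$$

For $0<\sigma\le1$ let $\omega(t)=\sigma^{-\frac23\min(t/T,1)}$ and define, with time ranging over $[0,T_1]$,

$$\|w\|_{\mathbb X_\sigma}=\|\omega w\|_{C_tH}+\|\omega w\|_{L^2_tH^1},\qquad\|F\|_{\mathbb Y_\sigma}=\|\omega^2F\|_{L^2_tH^{-1}},$$

$$[w]_\sigma^2=\|w(0)\|^2+\sigma^{-2}\|w\|_{\mathcal H}^2,\qquad E_\sigma=\mathrm{span}\{e_j:\lambda_j\le3T^{-1}\log(1/\sigma)\}.$$

**Proposition 2.2** (Generalized stability)**.** *There is $C_0=C_0(R_2)$ such that the following holds for all $\sigma\in(0,1]$ and all $w=U\xi+\mathcal K_0F$.*

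*(i) $\|w\|_{\mathbb X_\sigma}\le C_0\big([w]_\sigma+\|F\|_{\mathbb Y_\sigma}\big)$.*

*(ii) There is $h\in E_\sigma$, depending linearly on $(\xi,F)$, such that*

$$\|h\|+\sigma^{-1}\|w-Uh\|_{\mathcal H}\le C_0\big(\|\xi\|+\|F\|_{\mathbb Y_\sigma}\big).$$

Both results are proved in Appendix A.

### 2.2 The change of variables

Given $\kappa\in(0,1)$, put $E=E_{\kappa^2}$ and let

$$\mathcal Sv=\operatorname*{argmin}_{h\in E}\ \|h\|^2+\kappa^{-2}\|v-Uh\|_{\mathcal H}^2.$$

For $\xi\in H$, consider the iteration

$$w^0=0,\qquad w^{k+1}=U\xi-(I-U\mathcal S)\mathcal K_0B(w^k,w^k). \tag{4}$$

Once $Ue_j$ is known for the $O(\log(1/\kappa))$ modes in $E$, each step costs one solve. Theorem 3.1 shows that (4) converges geometrically if $[U\xi]_\kappa<r_0$, where $r_0$ does not depend on $\kappa$. In that case we set

$$\psi(\xi)=\lim_kw^k(0),\qquad\Psi(\theta_*+\xi)=\theta_*+\psi(\xi).$$

Elsewhere we let $\Psi$ be the identity.

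### 2.3 Point estimation

Suppose that $\|\theta_0\|_\beta\le R$ for some $\beta>2$, and put $R_2=1+\sup\{\|\theta\|_2:\|\theta\|_\beta\le R\}$.

As in the plug-in method of [23], we begin with a linear regression. Let $\mathcal V\subset\mathcal H$ consist of the polynomials in $t$ of degree at most $k$ with coefficients in $\mathrm{span}\{e_j:\lambda_j\le k^2\}$. Let $\hat u$ be the least squares fit to the data in $\mathcal V$, and define

$$q(v)=\tfrac N2\|\hat u-P_{\mathcal V}v\|_N^2,\qquad v\in\mathcal H.$$

**Lemma 2.3.** *Let $p\ge4$ and $R_2\le M\le L^2$. There is $k\in[L,CM^CL]$ such that, for large $N$, the following holds with probability at least $1-N^{-p}$. First,*

$$\tfrac12\|v\|_{\mathcal H}\le\|v\|_N\le2\|v\|_{\mathcal H}\quad(v\in\mathcal V),\qquad\|\hat u-u_0\|_{\mathcal H}^2\le Ck^3/N.$$

*Second, whenever $\|\theta\|_2\le M$, we have $|u_\theta-P_{\mathcal V}u_\theta|\le N^{-p}$ on the support of the design, and*

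$$|\ell_N(\theta)-\ell_N(\theta_0)+q(u_\theta)-q(u_0)|\le N^{2-p}, \tag{5}$$

$$\ell_N(\theta)-\ell_N(\theta_0)\le Ck^3-cN\|u_\theta-u_0\|_{\mathcal H}^2. \tag{6}$$

The algorithms use $p=b+4$ and $M=R_2+1$. Then $\dim\mathcal V=O(L^3)$ and $\|\hat u-u_0\|_{\mathcal H}\le C_1\delta_N$ for a constant $C_1$. The data enter only through $\hat u$ and the empirical Gram matrix of $\mathcal V$.

The estimator depends on constants $R_1,\bar\delta$ and on a finite set $\mathcal N$ of trigonometric polynomials. These are specified in Appendix B.1 and do not depend on $N$.

1. Let $\theta_*$ minimise $\|\hat u-u_\theta\|_{\mathcal H}$ over $\mathcal N$, and set $\delta=\bar\delta$.
2. While $\tau:=\delta/(4R_1+4)\ge C_1\delta_N$, put $\kappa=\delta\log^{\beta/2}(1/\delta)$ and compute
$$\zeta=\operatorname*{argmin}_{\zeta\in E}\ \|\zeta\|_\beta^2+\tau^{-2}\|\hat u-u_*-U(\zeta-\theta_*)\|_{\mathcal H}^2. \tag{7}$$
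Then replace $\theta_*$ by $\Psi(\zeta)$ and $\delta$ by $\delta/2$.
3. Return $\hat\theta_N=\theta_*$.

Problem (7) is a regularised Gauss–Newton step, and $\Psi$ corrects its second-order error. There are $O(L)$ rounds, each with $O(L)$ solves.

**Theorem 2.4.** *Let $\beta>2$, $\eta>0$ and $\|\theta_0\|_\beta\le R$. For large $N$, with probability at least $1-N^{-b}$,*

$$\|\hat\theta_N-\theta_0\|\le C(\log N)^{-\beta/2},\qquad\|u_{\hat\theta_N}-u_0\|_{\mathcal H}\le C\delta_N,$$

$$\|u_{\hat\theta_N}(t)-u_0(t)\|\le\begin{cases}C_\eta N^{-t/(2T)+\eta},&0<t\le T,\\ C_t\,\delta_N,&t>T.\end{cases}$$

*Moreover, $\|\hat\theta_N\|_\beta\le R_1$, and $\hat\theta_N$ involves only modes with $\lambda_j\le CL$.*

The rate for $\theta_0$ and the exponent $t/(2T)$ cannot be improved in general, by a two-point argument as in [19]. For $f=0$, the field $R\lambda_j^{-\beta/2}e^{-\lambda_jt}e_j$ solves (1). If $\lambda_j$ is the first eigenvalue above $L/(2T)$, the Kullback–Leibler divergence between its data and those of the zero flow tends to zero.

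### 2.4 The posterior distribution

Let $\alpha>9$ and $\beta=\alpha-3$. Take $\theta_*=\hat\theta_N$ and $\kappa=L^{\alpha/2}N^{-1/2}$ in Section 2.2. The posterior of the linearised model is the Gaussian measure

$$d\Gamma_N(\zeta)=Z_\Gamma^{-1}\exp\big\{-q\big(u_*+U(\zeta-\theta_*)\big)\big\}\,d\Pi(\zeta).$$

**Theorem 2.5** (Non-linear Bernstein–von Mises theorem)**.** *Let $\|\theta_0\|_{\alpha-3}\le R$. For large $N$, with probability at least $1-N^{-b}$,*

$$\big\|\Pi(\cdot\mid Z^{(N)})-\Gamma_N\circ\Psi^{-1}\big\|_{TV}\le C(\log N)^{-(\alpha-9)/2}.$$

To reach polynomial precision we add a rejection step. For $\theta=\Psi(\zeta)$ let

$$r(\zeta)=q\big(u_*+U(\zeta-\theta_*)\big)-q(u_\theta)+\tfrac12\|P_E\zeta\|_\alpha^2-\tfrac12\|P_E\theta\|_\alpha^2+\log\big|\det D\Psi(\zeta)|_E\big|. \tag{8}$$

> *Posterior sampler.* Draw $\zeta\sim\Gamma_N$ and accept it with probability $\min(1,e^{r(\zeta)-1})$. Repeat at most $CL$ times. Return $\Psi(\zeta)$ for the first accepted draw, or $\hat\theta_N$ if there is none.

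This is the algorithm of Theorem 1.1. Its acceptance probability tends to $1/e$, so each further independent sample costs $O(\log N)$ solves on average.

## 3. An abstract linearisation theorem

We isolate the properties behind the construction of $\Psi$. Let $H,\mathcal H$ be Hilbert spaces, let $E\subset H$ be finite-dimensional, and let $\kappa\in(0,1)$. Let $\mathbb X,\mathbb Y$ be Banach spaces carrying equivalent norms indexed by $\sigma\in[\kappa,1]$, such that $\sigma\mapsto\|w\|_{\mathbb X_\sigma}$ is continuous and non-increasing.

Each $w\in\mathbb X$ has an initial value $w(0)\in H$ and an observed part in $\mathcal H$, both linear in $w$. These define $[w]_\sigma$ as before. Let $U:H\to\mathbb X$ and $\mathcal K_0:\mathbb Y\to\mathbb X$ be bounded and linear, with $(U\xi)(0)=\xi$ and $(\mathcal K_0F)(0)=0$. Let $B:\mathbb X\times\mathbb X\to\mathbb Y$ be bilinear. Assume that for some $C_0\ge1$ and all $\sigma\in[\kappa,1]$:

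- **(a)** $\|B(v,w)\|_{\mathbb Y_\sigma}\le C_0\|v\|_{\mathbb X_\sigma}\|w\|_{\mathbb X_\sigma}$ and $[w]_1\le C_0\|w\|_{\mathbb X_1}$.
- **(b)** If $w=U\xi+\mathcal K_0F$, then $\|w\|_{\mathbb X_\sigma}\le C_0([w]_\sigma+\|F\|_{\mathbb Y_\sigma})$.
- **(c)** $\min_{h\in E}[\mathcal K_0F-Uh]_\sigma\le C_0\|F\|_{\mathbb Y_\sigma}$.
- **(d)** The equation $w=U\xi-\mathcal K_0B(w,w)$ has a unique solution $w_\xi$. It is $C^1$ in $\xi$, and $\|w_\xi\|_{\mathbb X_1}+\|U\xi\|_{\mathbb X_1}\le C_0\|\xi\|$.

**Theorem 3.1.** *There are $r_0,C>0$, depending only on $C_0$, with the following properties. If $\rho:=[U\xi]_\kappa<r_0$, then (4) converges to $w_{\psi(\xi)}$, with error at most $2^{-k}$ in $\mathbb X_\kappa$ after $k$ steps. The map $\psi$ is injective and $C^1$, with $\|D\psi\|\le C/\kappa$. Moreover:*

*(i) $\psi(\xi)-\xi\in E$ and $\|\psi(\xi)-\xi\|+\kappa^{-1}\|w_{\psi(\xi)}-U\xi\|_{\mathcal H}\le C\rho^2$.*

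*(ii) If $[w_{\xi'}]_\kappa<r_0/2$, then $\xi'=\psi(\xi)$ for some $\xi$ with $[U\xi]_\kappa\le2[w_{\xi'}]_\kappa$.*

*(iii) $\big|\log|\det D\psi(\xi)|_E|\big|\le C\rho\dim E$.*

The proof is in Appendix C. The last assertion is not a consequence of the first, since $D\psi$ need not be close to the identity.

For the Navier–Stokes equations, $w_\xi=u_{\theta_*+\xi}-u_*$. Condition (a) follows from $\|B(v,w)\|_{-1}\le C\|v\|_{L^4}\|w\|_{L^4}$ and Ladyzhenskaya's inequality. Conditions (b) and (c) follow from Proposition 2.2. Condition (d) is the standard well-posedness theory in two dimensions [8]. Its constant does not depend on $\xi$ because $\langle B(w,w),w\rangle=0$.

## 4. Further remarks and future directions

*Constants.* Our results concern the dependence on $N$. The constants, and in particular the size of the starting set $\mathcal N$, may be very large at small viscosity. We have not tried to optimise the condition $\alpha>9$.

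*Other models.* The proof of Proposition 2.2 uses only that the linearised operator is a first-order perturbation of $\partial_t+A$ with coefficients analytic in time. It therefore applies to other dissipative systems. The uniformity of Lemma 2.1 over all perturbations relies on conservation of enstrophy. Coefficient problems with boundary data, such as the Calderón problem, are not covered.

*Markov chains and uncertainty quantification.* We do not show that standard Markov chains mix rapidly from a cold start. Nor do we study the frequentist coverage of credible sets, for which Theorem 2.5 is a natural starting point.

## Appendix A. Auxiliary PDE results

We use three classical facts about (1) on $\mathbb T^2$.

- **(F1)** $\langle B(w,w),w\rangle=\langle B(w,w),Aw\rangle=0$ for $w\in H^2$ [8].
- **(F2)** Bounded sets of initial values in $H^2$ give solutions bounded in $C([0,T_1];H^2)$ [8].
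- **(F3)** Let $t_0>0$, $M\ge1$ and $\|\theta\|_1\le M$. For some $\varrho\ge cM^{-C}$, the solution extends holomorphically to the complex $\varrho$-neighbourhood of $[t_0,T_1]$, where it satisfies $\|e^{\varrho A^{1/2}}u_\theta(z)\|_1\le CM$. This is the local estimate of [12], restarted using $\sup_t\|u_\theta(t)\|_1\le CM$.

Let $a=(u_\theta+u_{\theta'})/2$ with $\|\theta\|_2,\|\theta'\|_2\le R_2$, and set $V(t)w=B(a,w)+B(w,a)$. The equation

$$w'+Aw+V(t)w=0 \tag{9}$$

is satisfied by $u_\theta-u_{\theta'}$, and by $Uh$ when $\theta=\theta'=\theta_*$. Sobolev embedding gives $\|Vw\|+\|V^*w\|\le C\|a\|_2\|w\|_1$, which by (F2) is at most $c_V\|w\|_1$. By (F3), $V$ and $V^*$ extend holomorphically, with a bound of the same form, to a neighbourhood of each interval $[t_0,T_1]$.

For a solution $w$, let $Q=\|w\|_1^2/\|w\|^2\ge\lambda_1$ be its Dirichlet quotient. Since $\langle Aw,(A-Q)w\rangle=\|(A-Q)w\|^2$, we have

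$$Q'=\frac{-2\|(A-Q)w\|^2-2\langle Vw,(A-Q)w\rangle}{\|w\|^2}\le c_V^2Q,\qquad\Big|\frac d{dt}\log\|w\|+Q\Big|\le c_V\sqrt Q. \tag{10}$$

In particular, a non-zero solution never vanishes.

### A.1 Proof of Lemma 2.1

Take $a=u_*$ and $h\neq0$. The function $u_{\theta_*+h}-u_*$ solves (9) with the additional term $B(w,w)$. By (F1), this term contributes to neither formula in (10). Hence in both cases $Q(t)\le CQ(0)$ on $[0,T_1]$, and

$$\|h\|\le e^{CQ(0)}\|w\|_{\mathcal H}.$$

So either $\|h\|\le e^{-l/8}$, or $Q(0)\ge2cl$ for a constant $c\in(0,1)$. In the second case,

$$2cl\|h\|^2\le\|h\|_1^2\le cl\|h\|^2+\sum_{\lambda_j>cl}\lambda_j\langle h,e_j\rangle^2\le cl\|h\|^2+(cl)^{1-s}|h|_{s,l}^2.$$

This proves the claim. ∎

### A.2 Sharp logarithmic convexity

Inequality (10) allows $Q$ to grow by a large factor. The next lemma shows that this does not happen at high frequencies.

**Lemma A.1.** *For every $\eta\in(0,1)$ there are $C_\eta,\mu_\eta$ such that every non-zero solution of (9) on a subinterval of $[0,T_1]$ satisfies*

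$$Q(t)\le(1+\eta)Q(s)+C_\eta\qquad(s\le t). \tag{11}$$

*For $\mu\ge\mu_\eta$ and $t_-\le t\le t_+$, it also satisfies*

$$\begin{aligned}Q(t)\ge\mu&\ \Longrightarrow\ \|w(t)\|\le e^{-(1-\eta)\mu(t-t_-)}\|w(t_-)\|,\\ Q(t)\le\mu&\ \Longrightarrow\ \|w(t)\|\le e^{(1+\eta)\mu(t_+-t)}\|w(t_+)\|.\end{aligned} \tag{12}$$

*In particular, $\|w(t)\|$ is at most the sum of the two right-hand sides. The same holds for the adjoint equation, with time reversed.*

*Proof.* We may assume $Q_0:=Q(s)<\infty$. Choose $d>0$ with $e^{4c_V^2d}\le1+\eta/2$. If $t-s\le4d$, then (11) follows from (10), so assume $t-s>4d$.

*Step 1: Complex time.* Write Duhamel's formula from time $s+d/2$ for the analytic semigroup $e^{-zA}$. Picard iteration extends $w$ holomorphically, with values in $H^1$, to a neighbourhood of the rectangle

$$\mathcal R=\{x+iy:\ s+d\le x\le t-d,\ |y|\le d'\}.$$

Here $d'\in(0,d/4)$ does not depend on $w$. Each point of $\mathcal R$ is reached from the real point $x-|y|$ in one of the directions $e^{\pm i\pi/4}$. Along such a segment, the computation in (10) holds with the negative term multiplied by $\cos(\pi/4)$. Thus $w\neq0$ and $Q\le CQ_0$ on $\mathcal R$.

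The function $\phi(x,y)=\log\|w(x+iy)\|$ is subharmonic. Since $\langle Aw,w\rangle$ is real, it satisfies

$$\partial_x\phi=-Q+O(\sqrt{Q_0}),\qquad\partial_y\phi=O(\sqrt{Q_0})\qquad\text{on }\mathcal R.$$

*Step 2: Testing subharmonicity.* Let $\chi_1$ be a smooth function supported in $(s+d,t-d)$ that increases to $1$, equals $1$ on $[s+2d,t-2d]$, and then decreases. We may take $|\chi_1''|\le Cd^{-2}$. Let $\chi_2$ be a smooth probability density supported in $(-d',d')$. We have $\phi(x,y)=\phi(x,0)+O(\sqrt{Q_0})$ and $\int\chi_2''=0$. Hence

$$0\le\iint\phi\,(\chi_1''\chi_2+\chi_1\chi_2'')=\int\phi(x,0)\chi_1''\,dx+O(\sqrt{Q_0})=\int Q\chi_1'\,dx+O(\sqrt{Q_0}).$$

By (10), the last integral is at most $e^{2c_V^2d}Q(s)-e^{-2c_V^2d}Q(t)$. Therefore $Q(t)\le(1+\eta/2)Q_0+C\sqrt{Q_0}$, which gives (11).

*Step 3: Decay rates.* Apply (11) with $\eta/2$, and use the second inequality in (10). If $Q(t)\ge\mu$ and $\mu$ is large, the decay rate $-\frac d{dt}\log\|w\|$ is at least $(1-\eta)\mu$ at all earlier times. If $Q(t)\le\mu$, it is at most $(1+\eta)\mu$ at all later times. Integration gives (12). ∎

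### A.3 Proof of Proposition 2.2

Write $\sigma=e^{-\Lambda T}$. For bounded $\Lambda$, both claims follow from the energy estimate with $h=0$. We may therefore assume that $\Lambda$ is large. Let $U(t,s)$ be the propagator of (9) for $a=u_*$. Throughout, (12) is used with $\eta=1/100$.

*Step 1: A single impulse.* Let $s\in[0,T]$ and $z\in H^1$. We construct $h_s(z)\in E_\sigma$, linear in $z$, such that

$$g(t)=1_{\{t\ge s\}}U(t,s)z-U(t,0)h_s(z)$$

satisfies

$$\|g(t)\|\le Ce^{\frac54\Lambda s-\Lambda t}\big(\|z\|+\Lambda^{-1/2}\|z\|_1\big),\qquad0\le t\le T. \tag{13}$$

Normalise the last bracket to $1$. Put $\mu=\frac98\Lambda$ and $\sigma'=e^{-(1-\eta)\mu T}$.

Consider an adjoint solution $\phi(t)=U(T,t)^*\phi_T$. If its Dirichlet quotient at time $0$ is at most $\mu$, then $\|\phi(0)\|\le2\|P_{E_\sigma}\phi(0)\|$, because $E_\sigma$ contains all modes with $\lambda_j\le2\mu$. Otherwise (12) gives $\|\phi(0)\|\le\sigma'\|\phi_T\|$. Applying (12) at time $s$, we obtain

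$$\|\phi(s)\|\le2e^{(1+\eta)\mu s}\big(\|P_{E_\sigma}\phi(0)\|+\sigma'\|\phi_T\|\big).$$

Let $h=h_s(z)$ be the minimiser in the duality identity

$$\min_{h\in E_\sigma}\Big(\|h\|^2+\sigma'^{-2}\|U(T,s)z-U(T,0)h\|^2\Big)=\sup_{\phi_T\ne0}\frac{\langle z,\phi(s)\rangle^2}{\|P_{E_\sigma}\phi(0)\|^2+\sigma'^2\|\phi_T\|^2}.$$

The two displays give

$$\|h\|+\sigma'^{-1}\|g(T)\|\le Ce^{(1+\eta)\mu s}. \tag{14}$$

Next let $g_-=-U(s,0)h$, so that $g(s)=g_-+z$. We claim that $\|g_-\|\le Ce^{5\eta\mu s}$. We may assume that $\|g_-\|$ exceeds a large constant. There are two cases.

- If $Q(g_-)\ge(1-3\eta)\mu$, then (12) and (14) give $\|g_-\|\le e^{-(1-4\eta)\mu s}\|h\|\le Ce^{5\eta\mu s}$.
- Otherwise, the inequality
$$\sqrt{Q(g_-+z)}\le\frac{\sqrt{Q(g_-)}\,\|g_-\|+\sqrt\Lambda}{\|g_-\|-1}$$
shows that $Q(g(s))\le(1-2\eta)\mu$. Then (12) and (14) give $\|g(s)\|\le e^{(1-\eta)\mu(T-s)}\|g(T)\|\le Ce^{2\eta\mu s}$.

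This proves the claim. Consequently $\|g(t)\|\le Ce^{(1+\eta)\mu s-(1-4\eta)\mu t}$ at both ends of each of the intervals $[0,s)$ and $[s,T]$. On each interval $g$ solves (9). Using (12) with $(1-5\eta)\mu$ in place of $\mu$, we find

$$\|g(t)\|\le Ce^{(1+\eta)\mu s-(1-6\eta)\mu t},\qquad0\le t\le T.$$

Since $(1+\eta)\mu\le\frac54\Lambda$ and $(1-6\eta)\mu\ge\Lambda$, this is (13).

*Step 2: Proof of (ii).* Let $a_0=\|\xi\|+\|F\|_{\mathbb Y_\sigma}$. On $[0,T]$, solve the damped equation $\mathcal Lv+2\Lambda v=F$, $v(0)=\xi$. The energy estimate for $\tilde v=e^{4\Lambda t/3}v$ gives

$$\sup_t\|\tilde v\|^2+\int_0^T\big(\|\tilde v\|_1^2+\Lambda\|\tilde v\|^2\big)dt\le Ca_0^2.$$

Put $z(s)=2\Lambda v(s)$, so that $w(t)=v(t)+\int_0^tU(t,s)z(s)\,ds$. By the Cauchy–Schwarz inequality,

$$\int_0^Te^{\frac54\Lambda s}\big(\|z\|+\Lambda^{-1/2}\|z\|_1\big)ds=2\sqrt\Lambda\int_0^Te^{-\Lambda s/12}\big(\sqrt\Lambda\|\tilde v\|+\|\tilde v\|_1\big)ds\le Ca_0.$$

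Set $h=\int_0^Th_s(z(s))\,ds$. Integrating (13) yields

$$\|(w-Uh)(t)\|\le Ca_0e^{-\Lambda t},\qquad0\le t\le T. \tag{15}$$

At $t=0$ this bounds $\|h\|$. On $[T,T_1]$, the source has norm at most $\sigma^{4/3}a_0$ in $L^2_tH^{-1}$. The energy estimate thus gives $\|(w-Uh)(t)\|\le C\sigma a_0$ on that interval, which proves (ii).

*Step 3: Proof of (i).* Let $a_1=[w]_\sigma+\|F\|_{\mathbb Y_\sigma}\ge a_0$. By (ii), $[Uh]_\sigma\le Ca_1$. Put $T_2=1.1\,T$. Since $\mathsf m([T,T_2])>0$, the energy estimate gives

$$\|Uh(T_2)\|\le C\|Uh\|_{\mathcal H}\le C\sigma a_1.$$

Apply (12) to $Uh$ on $[0,T_2]$ with $\mu=\frac56\Lambda$. We have $(1+\eta)\mu T_2\le\Lambda T$ and $(1-\eta)\mu\ge\frac45\Lambda$. Together with (15), this shows that $\|w(t)\|\le Ca_1e^{-4\Lambda t/5}$ on $[0,T]$.

Finally, $\mathcal L(\omega w)=\omega F+\omega'w$, and

$$\|\omega'w\|_{L^1_tH}\le Ca_1\Lambda\int_0^Te^{-2\Lambda t/15}dt\le Ca_1.$$

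The energy estimate for $\omega w$ proves (i). ∎

## Appendix B. Proofs for Section 2 and of Theorem 1.1

We take $N$ large and work on the event of Lemma 2.3, which is proved in Appendix D.

### B.1 Proof of Theorem 2.4

Set $R_1=(1+C_0)R+4$, with $C_0=C_0(R_2)$ from Proposition 2.2.

*Step 1: One round.* We claim that the following holds if $\bar\delta$ is small enough. Suppose that $\delta\le\bar\delta$ and

$$\|\theta_*\|_\beta\le R_1,\qquad\|u_*-u_0\|_{\mathcal H}\le\delta,\qquad\|\hat u-u_0\|_{\mathcal H}\le\tau.$$

Then $\theta_+=\Psi(\zeta)$, with $\zeta$ from (7), lies in $E$ and satisfies

$$\|\theta_+\|_\beta\le R_1-\tfrac12,\qquad\|u_{\theta_+}-u_0\|_{\mathcal H}\le\delta/3. \tag{16}$$

Write $l=\log(1/\delta)$ and $\rho=l^{-\beta/2}$, so that $\kappa=\delta/\rho$. The modes in $E$ are those with $\lambda_j\le\lambda_E:=6T^{-1}\log(1/\kappa)\asymp l$.

Lemma 2.1 with base point $\theta_0$ gives $\|\theta_*-\theta_0\|\le C\rho$. By interpolation, $\|\theta_*-\theta_0\|_2\le C\rho^{1-2/\beta}\le1$. Thus $\|\theta_*\|_2\le R_2$, and $[u_0-u_*]_\kappa\le C\rho$. Theorem 3.1(i) and (ii) provide $\zeta_0\in\theta_0+E$ with

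$$\|\zeta_0-\theta_0\|_\beta\le C\lambda_E^{\beta/2}\rho^2\le C\rho,\qquad\|u_0-u_*-U(\zeta_0-\theta_*)\|_{\mathcal H}\le C\delta\rho.$$

Let $z=(I-P_E)\theta_0$, so that $\|z\|\le R\lambda_E^{-\beta/2}$. Proposition 2.2(ii) with $\sigma=\kappa^2$ gives $h\in E$ such that $\|h\|_\beta\le C_0R$ and $\|U(z-h)\|_{\mathcal H}\le C\kappa^2$. Then $\zeta_1=\zeta_0-z+h$ lies in $E$. For small $\bar\delta$ it satisfies

$$\|\zeta_1\|_\beta\le(1+C_0)R+1,\qquad\|\hat u-u_*-U(\zeta_1-\theta_*)\|_{\mathcal H}\le2\tau.$$

The minimum in (7) is therefore at most $(R_1-1)^2$. It follows that

$$\|\zeta\|_\beta\le R_1-1,\qquad\|u_0-u_*-U(\zeta-\theta_*)\|_{\mathcal H}\le R_1\tau\le\delta/4.$$

In particular $\|U(\zeta-\theta_*)\|_{\mathcal H}\le2\delta$, and Lemma 2.1 gives $[U(\zeta-\theta_*)]_\kappa\le C\rho$. By Theorem 3.1(i), $\theta_+\in E$ and

$$\|\theta_+-\zeta\|_\beta\le C\rho,\qquad\|u_{\theta_+}-u_0\|_{\mathcal H}\le\delta/4+C\delta\rho.$$

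This proves (16).

*Step 2: Initialisation.* The ball $\{\|\theta\|_\beta\le R\}$ is compact in $H$, and $\theta\mapsto u_\theta\in\mathcal H$ is Lipschitz on it. It thus contains a finite set $\mathcal N$ of trigonometric polynomials such that $\min_{\theta\in\mathcal N}\|u_\theta-u_0\|_{\mathcal H}\le\bar\delta/2$ for every $\theta_0$ in the ball. The first base point then satisfies $\|u_*-u_0\|_{\mathcal H}\le\bar\delta/2+2C_1\delta_N\le\bar\delta$.

By induction, $\|\hat\theta_N\|_\beta\le R_1$ and $\|u_{\hat\theta_N}-u_0\|_{\mathcal H}\le C\delta_N$. Lemma 2.1 gives the rate for $\hat\theta_N$, and by interpolation $\|\hat\theta_N-\theta_0\|_2\to0$.

*Step 3: Positive times.* The difference $w=u_{\hat\theta_N}-u_0$ solves (9). For $t>T$ we have $\mathsf m([T,t])>0$, so the energy estimate gives $\|w(t)\|\le C_t\delta_N$.

For $t\le T$, apply (12) with a small $\eta'$ on $[0,(1+\eta')T]$, choosing $\mu$ by $(1+\eta')^2\mu T=\log(1/\delta_N)$. This gives $\|w(t)\|\le Ce^{-(1-\eta')\mu t}$. The stated bound follows when $\eta'$ is small in terms of $\eta$. ∎

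### B.2 Proof of Theorem 2.5

Write $|\cdot|=|\cdot|_{\alpha,L}$ and $\rho=L^{(3-\alpha)/2}$, so that $\kappa\rho=\delta_N$. From the definitions and Theorem 2.4,

$$|\theta_0|+\|\theta_*\|_\alpha\le CL^{3/2},\qquad\|\theta_*-\theta_0\|\le C\rho,\qquad\|P_Eh\|_\alpha\le C|h|.$$

Splitting the modes at $\lambda_j=L$ gives

$$\|h\|_2\le L\|h\|+L^{1-\alpha/2}|h|. \tag{17}$$

Under the prior, $\mathbb E|\theta|^2\le CL$, and $|\cdot|$ is dominated by the Cameron–Martin norm $\|\cdot\|_\alpha$. Gaussian concentration [14] therefore gives, for fixed $K\ge1$,

$$\Pi\big(|\theta|>KL^{3/2}\big)\le e^{-K^2L^3/4}. \tag{18}$$

Define

$$\Omega_K=\big\{\zeta:\ |\zeta|\le KL^{3/2},\ \|U(\zeta-\theta_*)\|_{\mathcal H}\le K\delta_N\big\}.$$

*Step 1: The density ratio.* Fix $K$, let $\zeta\in\Omega_K$, and put $\theta=\Psi(\zeta)$. Constants in this step may depend on $K$. Lemma 2.1 gives $\|\zeta-\theta_*\|\le C\rho$, and hence $[U(\zeta-\theta_*)]_\kappa\le C\rho$. By Theorem 3.1,

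$$\|u_\theta-u_*-U(\zeta-\theta_*)\|_{\mathcal H}\le C\delta_N\rho,\qquad\|\theta-\zeta\|_\alpha\le CL^{\alpha/2}\rho^2=CL^{3/2}\rho.$$

In (8), the two values of $q$ thus differ by at most $CN\delta_N^2\rho=CL^3\rho$. The two prior terms also differ by at most $CL^3\rho$, and the Jacobian term is $O(L\rho)$. Hence

$$\sup_{\Omega_K}|r|\le CL^3\rho=CL^{-(\alpha-9)/2}. \tag{19}$$

By (17), we also have $\|\theta-\theta_0\|_2\le1$, so (5) applies to $\theta$.

The prior is the product of its marginals on $E$ and $E^\perp$. The map $\Psi$ fixes the $E^\perp$ component, and it is injective and $C^1$ on each slice. The finite-dimensional change of variables formula gives, for Borel sets $S\subset\Omega_K$,

$$\int_{\Psi(S)}e^{-q(u_\theta)}\,d\Pi(\theta)=Z_\Gamma\int_Se^{r}\,d\Gamma_N. \tag{20}$$

*Step 2: Concentration of $\Gamma_N$.* Proposition 2.2(ii) with $\sigma=1/N$ gives a bounded linear map $\zeta\mapsto h(\zeta)$ of rank $O(L)$ such that $\|U(\zeta-h(\zeta))\|_{\mathcal H}\le C\|\zeta\|/N$. Under the prior, $h(\zeta)$ is a centred Gaussian vector in dimension $O(L)$ with bounded covariance. Consequently

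$$\Pi\big(\|U\zeta\|_{\mathcal H}\le\delta_N\big)\ge\Pi\big(\|h(\zeta)\|\le N^{-1}\big)-\Pi\big(\|\zeta\|>N^{1/4}\big)\ge e^{-CL^2}.$$

Shifting a symmetric set by $\theta_*$ reduces its prior mass by at most the factor $e^{-\|\theta_*\|_\alpha^2/2}$ [14]. On the shifted set, $q(u_*+U(\zeta-\theta_*))\le CL^3$. Hence $Z_\Gamma\ge e^{-CL^3}$.

For $\|h\|_2\le1$ and $\epsilon=N^{-p/2}$, conditions (a) and (d) give $\|u_{\theta_*+\epsilon h}-u_*-\epsilon Uh\|_{\mathcal H}\le C\epsilon^2$. With Lemma 2.3, this shows that $\|(I-P_{\mathcal V})Uh\|_{\mathcal H}\le CN^{-p/2}$.

It follows that $q(u_*+U(\zeta-\theta_*))\ge cK^2L^3$ whenever $K$ is large, $|\zeta|\le KL^{3/2}$ and $\zeta\notin\Omega_K$. Together with (18), we conclude that there is $K_0$ such that

$$\Gamma_N(\Omega_K^c)\le e^{-L^3}\qquad(K\ge K_0). \tag{21}$$

*Step 3: Concentration of the posterior.* Combining (5) and (19)–(21) for $K=K_0$ gives a constant $C_2$ with

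$$\int e^{\ell_N(\theta)-\ell_N(\theta_0)}\,d\Pi(\theta)\ge e^{-C_2L^3}. \tag{22}$$

We now remove three sets, each of posterior mass at most $e^{-L^3}$.

First, the likelihood ratio has expectation one under the law of the data. By (18), (22) and Markov's inequality, we may remove $\{|\theta|>K_1L^{3/2}\}$ for a large constant $K_1$. This fails only on an event of probability at most $e^{-L^3}$.

The remaining $\theta$ satisfy $\|\theta\|_2\le L^2$. Apply Lemma 2.3 a second time, with $M=L^2$. By (6) and (22), we may remove those $\theta$ with $\|u_\theta-u_0\|_{\mathcal H}>N^{-1/3}$.

For the $\theta$ that are left, Lemma 2.1 with base point $\theta_0$ gives $\|\theta-\theta_0\|\le C\rho$. By (17), $\|\theta\|_2\le R_2$. Now (6) with the original value of $M$ allows us to remove those with $\|u_\theta-u_0\|_{\mathcal H}>C\delta_N$.

Every remaining $\theta$ satisfies $[u_\theta-u_*]_\kappa\le C\rho$. By Theorem 3.1(i) and (ii), it equals $\Psi(\zeta)$ for some $\zeta$ with

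$$\|U(\zeta-\theta_*)\|_{\mathcal H}\le C\delta_N,\qquad|\zeta-\theta|\le CL^{3/2}\rho.$$

Thus, for a sufficiently large constant $K\ge K_0$,

$$\Pi\big(\Psi(\Omega_K)^c\mid Z^{(N)}\big)\le3e^{-L^3}. \tag{23}$$

*Step 4: Conclusion.* Let $\tilde\Gamma_N$ be the probability measure proportional to $1_{\Omega_K}e^r\,d\Gamma_N$. By (5), (20) and (23),

$$\big\|\Pi(\cdot\mid Z^{(N)})-\tilde\Gamma_N\circ\Psi^{-1}\big\|_{TV}\le CN^{-b-2}. \tag{24}$$

By (19) and (21), $\|\tilde\Gamma_N-\Gamma_N\|_{TV}\le CL^{-(\alpha-9)/2}$. The excluded events have total probability at most $2N^{-p}+e^{-L^3}\le N^{-b}$. ∎

### B.3 Proof of Theorem 1.1

*Step 1: Exact operations.* By (21), all proposals lie in $\Omega_K$ except with probability $CLe^{-L^3}$. On $\Omega_K$ we have $|r|\le1$, so each proposal is accepted with probability at least $e^{-2}$, and an accepted proposal has law $\tilde\Gamma_N$. With $CL$ attempts, the probability that all are rejected is at most $N^{-b-2}$. By (24), the law of the output is within $CN^{-b-2}$ of the posterior in total variation.

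*Step 2: Counting solves.* Let $n=\dim\mathcal V=O(L^3)$. Forming the Gram matrix and $\hat u$ costs $O(Nn^2)$ operations. The estimator requires $O(L^2)$ solves.

In a basis of $\mathcal V$ that is orthonormal for $\|\cdot\|_N$, we can write

$$q\big(u_*+U(\zeta-\theta_*)\big)=\tfrac12|y-W\zeta|_{\mathbb R^n}^2$$

for some $y\in\mathbb R^n$ and $W:H\to\mathbb R^n$. The operator $W^*$ is obtained from $n$ adjoint solves. If $\zeta'\sim\Pi$ and $g\sim N(0,I_n)$ are independent, then

$$\zeta=\zeta'+A^{-\alpha}W^*(I+WA^{-\alpha}W^*)^{-1}(y-g-W\zeta') \tag{25}$$

has law $\Gamma_N$. For each proposal, $O(L)$ steps of (4) give $\Psi(\zeta)$ to any fixed polynomial precision. By formula (26) below, $O(L)$ further solves give the determinant in (8). The total is $O(L^3)$ solves.

*Step 3: Discretisation.* Appendix D.2 shows that polynomially many arithmetic operations suffice to compute $\Psi(\zeta)$ and $r(\zeta)$ to accuracy $N^{-b-2}$, except with probability $N^{-b-2}$ per proposal. Run the exact and the discretised samplers with the same base point and the same random inputs. Except with probability $CLN^{-b-2}$, they make the same decisions and return outputs within $N^{-b-2}$ of each other. Together with Step 1, this gives the required coupling. ∎

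## Appendix C. Proof of Theorem 3.1

*Step 1: Construction.* Let $\mathcal K=(I-U\mathcal S)\mathcal K_0$. The definition of $\mathcal S$ and (c) give $[\mathcal KF]_\kappa\le C_0\|F\|_{\mathbb Y_\kappa}$. By (b),

$$\|\mathcal KF\|_{\mathbb X_\kappa}\le2C_0^2\|F\|_{\mathbb Y_\kappa},\qquad\|U\xi\|_{\mathbb X_\kappa}\le C_0\rho.$$

By (a), for small $r_0$ the map $w\mapsto U\xi-\mathcal KB(w,w)$ is a $\frac12$-contraction of the ball of radius $2C_0r_0$ in $\mathbb X_\kappa$. Its fixed point $w$ has norm at most $2C_0\rho$. By the implicit function theorem, $w$ is $C^1$ in $\xi$, with derivative bounded by $C/\kappa$.

The fixed point equation reads

$$w=U\psi(\xi)-\mathcal K_0B(w,w),\qquad\psi(\xi)=\xi+\mathcal S\mathcal K_0B(w,w).$$

Hence $w=w_{\psi(\xi)}$ and $\psi(\xi)-\xi\in E$. Moreover, $[w-U\xi]_\kappa=[\mathcal KB(w,w)]_\kappa\le C\rho^2$, which is (i). Finally, the map

$$\varphi(\xi')=\xi'+\mathcal S(w_{\xi'}-U\xi')$$

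satisfies $\varphi\circ\psi=\mathrm{id}$, so $\psi$ is injective.

*Step 2: The range.* Let $w=w_{\xi'}$ and $a=[w]_\kappa<r_0/2$. The continuous function $x(\sigma)=\|w\|_{\mathbb X_\sigma}$ satisfies $x(1)\le C_0a$ by (d). By (a) and (b),

$$x(\sigma)\le C_0a+C_0^2x(\sigma)^2,\qquad\kappa\le\sigma\le1.$$

For small $r_0$, continuity in $\sigma$ gives $x(\kappa)\le2C_0a$. By the definitions, $w=U\varphi(\xi')-\mathcal KB(w,w)$. Thus $[U\varphi(\xi')]_\kappa\le a+Ca^2\le2a$, and $w$ is the fixed point belonging to $\xi=\varphi(\xi')$. This proves (ii).

*Step 3: The Jacobian.* Let $w=w_{\psi(\xi)}$, and let $\tilde U$ be the derivative of $\xi'\mapsto w_{\xi'}$ at $\psi(\xi)$. For $g\in E$, the function $v=\tilde Ug$ satisfies

$$v=Ug+\mathcal K_0F,\qquad F=-B(w,v)-B(v,w).$$

For every $\sigma\in[\kappa,1]$, condition (a) and monotonicity of the norms give $\|F\|_{\mathbb Y_\sigma}\le C\rho\|v\|_{\mathbb X_\sigma}$. This term can be absorbed in (b), so $\|F\|_{\mathbb Y_\sigma}\le C\rho[v]_\sigma$. By (c), there is $g'\in E$ with

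$$[\tilde Ug-Ug']_\sigma\le C\rho\,[\tilde Ug]_\sigma.$$

From now on regard $U$ and $\tilde U$ as maps $E\to\mathcal H$, with ordered singular values $s_j$ and $\tilde s_j$. Let $\pi_\sigma$ and $\tilde\pi_\sigma$ be the orthogonal projections of $E\oplus\mathcal H$ onto the graphs of $U/\sigma$ and $\tilde U/\sigma$. These graphs have the same finite dimension. The last display therefore shows that all principal angles between them are $O(\rho)$, and that $\|\pi_\sigma-\tilde\pi_\sigma\|\le C\rho$.

The non-zero singular values of $\pi_\sigma$, followed by the projection onto $E$, are $(1+s_j^2/\sigma^2)^{-1/2}$. Weyl's inequality gives

$$\big|(1+s_j^2/\sigma^2)^{-1/2}-(1+\tilde s_j^2/\sigma^2)^{-1/2}\big|\le C\rho\qquad(\kappa\le\sigma\le1).$$

For each $j$, choose $\sigma=\min(1,\max(s_j,\kappa))$. Since $s_j\le C$, the ratio $s_j/\sigma$ is bounded, and so

$$|\tilde s_j^2-s_j^2|\le C\rho\sigma^2\le C\rho(\kappa^2+s_j^2).$$

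Now $\mathcal S=(\kappa^2+U^*U)^{-1}U^*$. Differentiating $\varphi\circ\psi=\mathrm{id}$ gives

$$\big(D\psi(\xi)|_E\big)^{-1}=I+\mathcal S(\tilde U-U)=(\kappa^2+U^*U)^{-1}(\kappa^2+U^*\tilde U). \tag{26}$$

Let $a_j$ be the principal angles between the two graphs for $\sigma=\kappa$. Take polar decompositions of the maps $g\mapsto(\kappa g,Ug)$ and $g\mapsto(\kappa g,\tilde Ug)$. They show that the determinant of (26) has modulus

$$\prod_{j=1}^{\dim E}\Big(\frac{\kappa^2+\tilde s_j^2}{\kappa^2+s_j^2}\Big)^{1/2}\cos a_j.$$

Each factor is $1+O(\rho)$, which proves (iii). ∎

## Appendix D. Two auxiliary results

### D.1 Proof of Lemma 2.3

All suprema are taken over the support of the design. We have $\dim\mathcal V\le Ck^3$. Expansion in Fourier modes, and in Legendre polynomials when $\mathsf m$ is uniform on an interval, gives $\|v\|_\infty\le Ck^2\|v\|_{\mathcal H}$ for $v\in\mathcal V$.

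By (F3), Fourier truncation and polynomial approximation of holomorphic functions give

$$\inf_{v\in\mathcal V}\|u_\theta-v\|_\infty\le CM\varrho^{-C}e^{-c\varrho k}.$$

Replacing the best approximation by $P_{\mathcal V}u_\theta$ loses at most a factor $Ck^2$. A suitable $k\le CM^CL$ therefore achieves $\|u_\theta-P_{\mathcal V}u_\theta\|_\infty\le N^{-p}$.

In an orthonormal basis of $\mathcal V$, the empirical Gram matrix is an average of independent positive semi-definite matrices with mean $I$ and norm at most $Ck^4$. By the matrix Chernoff inequality [22], its spectrum lies in $[1/2,2]$ except with probability $Ck^3e^{-cN/k^4}$.

Given the design, $N$ times the squared empirical norm of the projected noise is chi-squared with at most $Ck^3$ degrees of freedom. It is thus $O(k^3)$ except with probability $e^{-k^3}$. This proves the bound for $\hat u$. Likewise, $\|Y\|_N\le C$ except with probability $e^{-cN}$.

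On these events, orthogonality of the least squares residual gives

$$\ell_N(\theta)=-\tfrac N2\|Y-P_{\mathcal V}u_\theta\|_N^2+O(L^CN^{1-p})=-\tfrac N2\|Y-\hat u\|_N^2-q(u_\theta)+O(L^CN^{1-p}).$$

This proves (5). Inequality (6) follows from (5), since $q(u_0)\le Ck^3$ and $q(u_\theta)\ge cN\|u_\theta-u_0\|_{\mathcal H}^2-Ck^3$. ∎

### D.2 Discretisation

We count real arithmetic operations, evaluations of elementary functions, and standard normal or uniform draws at unit cost. All iteration counts and grid sizes are fixed in advance, so the runtime is deterministic.

*Solves.* Use the Fourier–Galerkin system on the first $D$ modes. It obeys the same energy and enstrophy estimates as the continuous equations. For a linear solve, put $a=\|\xi\|_1+\|F\|_{L^2_tH}$. The exact and Galerkin solutions both satisfy $\|A^{1/2}w\|_{\mathbb X_1}\le Ca$. The energy estimate for their difference bounds it by $CaD^{-1/2}$ in $\mathbb X_1$. The same error rate holds for (1) on bounded subsets of $H^2$. By Appendix B, all points at which we linearise lie in such a set.

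The Galerkin flow is Lipschitz in $H$ uniformly in $D$, and its vector field has derivatives bounded by powers of $D$. Euler's method with step $D^{-C}$ and piecewise linear interpolation therefore adds an error $O(D^{-2})$, relative to the size of the inputs. By the inverse inequality, the bounds above persist. Each solve costs $D^{O(1)}$ operations.

*The iteration (4).* Ladyzhenskaya's inequality gives

$$\|B(w,w)\|_{L^2_tH}\le C\|w\|_{\mathbb X_1}\|A^{1/2}w\|_{\mathbb X_1}.$$

Decrease $r_0$ if necessary. As long as the computed iterates remain in the contraction ball, they then satisfy

$$\|A^{1/2}w^{k+1}\|_{\mathbb X_1}\le CL^C+\tfrac12\|A^{1/2}w^k\|_{\mathbb X_1}.$$

The weights and the norm of $\mathcal S$ are at most $N^C$. Each step thus commits an error of at most $N^CD^{-1/2}$ in $\mathbb X_\kappa$. Since the exact map is a $\frac12$-contraction, the accumulated error is at most twice this amount. By induction, the iterates do remain in the ball when $D$ is a large power of $N$.

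*Linear algebra.* The linear systems defining $\mathcal S$, (7) and (25) have norms and inverse norms at most $N^C$. The same holds for (26), because $\|D\psi\|\le C/\kappa$. Their solutions, and the logarithm of the determinant, therefore amplify errors by at most $N^C$.

In (25), restrict $\zeta'$ and $A^{-\alpha}$ to the first $D'$ modes. The corresponding columns of $W$ can also be obtained from forward solves. The restriction changes $\zeta$ by at most $N^C/D'$ in mean.

Choose first $D'$ and then $D$ as sufficiently large powers of $N$, and run (4) for $CL$ steps. Then all errors are below any prescribed power of $1/N$, except with probability below any prescribed power.

*The estimator.* The margins in (16) absorb these errors. Each computed point serves as the exact base point of the next round, so errors do not accumulate between rounds. The conclusions of Theorem 2.4 therefore hold for the computed estimator, and the proofs in Appendices B.2 and B.3 use nothing else about it. ∎
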